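\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\dbar}{\overline\partial}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Co}{\mathscr C}
\newcommand{\Fs}{\mathscr F}
\newcommand{\Ss}{\mathscr S}
\newcommand{\hf}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

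\title[Cauchy--Riemann on convex domains of arbitrary type]{Exact Sobolev and H\"older Estimates for the $\overline\partial$-Equation on Convex Domains of Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct homotopy operators $\Hc_q$ for the $\dbar$-equation on every bounded convex domain in $\C^n$. For smooth boundaries we determine all estimates $H^{s,p}\to H^{s+\sigma,r}$ that gain regularity or integrability, and show that $\Hc_q$ attains each of them for all $s\in\R$. In particular $\Hc_q$ gains $1/m_q$ derivatives whenever the $q$-type $m_q$ is finite, whatever the other types are. For domains of type $m$ a $C^{m-1,1}$ boundary is enough, and for $n\ge3$ this is sharp. We also settle the sup-norm problem for $(0,1)$-forms on smooth bounded convex domains: the estimate always holds in $\C^2$, and it can fail in $\C^n$ for every $n\ge3$, together with the H\"older estimates and the $L^p$ estimates for large $p$.
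\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$, $n\ge2$, be a bounded convex domain, and let $\delta$ be the distance to $b\Omega$. For $\zeta\in\Omega$ let $\tau_j(\zeta)$ be the largest radius of a ball of complex dimension $n-j+1$ that is centered at $\zeta$ and lies in $\Omega$. Thus $\delta=\tau_1\le\dots\le\tau_n$. Our main result is the following.

\begin{thm}\label{Main}
Let $\Omega\subset\C^n$ be a bounded smooth convex domain with $q$-types $m_q\le\infty$. There are linear operators $\Hc_q:\Ss'(\Omega;\wedge^{0,q})\to\Ss'(\Omega;\wedge^{0,q-1})$, $1\le q\le n$, with the properties below. Here $\Hc_{n+1}:=0$, $s\in\R$ and $1<p\le r<\infty$.
\begin{enumerate}[(i)]
\item {\normalfont(Homotopy formula)} $f=\dbar\Hc_qf+\Hc_{q+1}\dbar f$ for all $f\in\Ss'(\Omega;\wedge^{0,q})$.
\item {\normalfont(Sobolev and H\"older)} If $m_q<\infty$, then $\Hc_q:H^{s,p}\to H^{s+1/m_q,p}$ and $\Hc_q:\Co^s\to\Co^{s+1/m_q}$.
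\item {\normalfont(Exact range)} Let $q\le n-1$, $\sigma\ge0$, $\theta:=\frac1p-\frac1r$ and $(\sigma,\theta)\neq(0,0)$. If
\begin{equation}\label{Star}
\Theta_{q,\theta}:=\frac{\tau_{n-q+1}^{\,1-2q\theta}}{(\tau_1\cdots\tau_{n-q})^{2\theta}}\le C\delta^\sigma\quad\text{in }\Omega,
\end{equation}
then $\Hc_q:H^{s,p}\to H^{s+\sigma,r}$ for every $s$. If \eqref{Star} fails, then for every $s$ there is a $\dbar$-closed $(0,q)$-form $f\in H^{s,p}$ such that $\dbar u=f$ has no solution in $H^{s+\sigma,r}$.
\item {\normalfont(Infinite type)} Without any type condition, $\Hc_q:H^{s,p}\to H^{s+\sigma,p}$ and $\Hc_q:\Co^s\to\Co^{s+\sigma}$ for every $\sigma<0$. If $q=n-1$ this holds for $\sigma=0$ as well.
\end{enumerate}
\end{thm}

Here $\Ss'(\Omega)$ is the space of extendable distributions, and $H^{s,p}$ and $\Co^s$ are the Sobolev--Bessel and H\"older--Zygmund spaces on $\Omega$. The $q$-type $m_q$ is the supremum of the orders of contact of $b\Omega$ with complex affine subspaces of dimension $q$. So $m_1\ge\dots\ge m_n=1$, and finite type means $m_1<\infty$.

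For smooth convex domains of finite type the following is known.
\begin{itemize}
\item Diederich--Fischer--Forn\ae ss \cite{DFF} and Cumenge \cite{Cum} proved the estimate $L^\infty\to C^{1/m_1}$. Fischer \cite{Fis} obtained $L^p$ estimates, Hefer \cite{Hef} replaced $m_1$ by $m_q$, and Alexandre \cite{Ale} treated $C^k$ data.
\item Yao \cite{Yao} proved (i) and (ii), together with $\Hc_q:H^{s,p}\to H^{s,r}$ for $\theta=1/r_q$, where $r_q:=(n-q+1)m_q+2q$. This is the result we improve.
\item Charpentier--Dupain \cite{CD} later obtained weighted Sobolev estimates of integer order, also on lineally convex domains of finite type.
\end{itemize}

Theorem \ref{Main} compares with \cite{Yao} as follows.
\begin{itemize}
\item The hypothesis $m_1<\infty$ is removed. The boundary may contain analytic sets of dimension $q-1$.
\item Condition \eqref{Star} holds whenever $m_q\sigma+r_q\theta\le1$, which recovers \cite[Theorem 1.1]{Yao}. It can hold in a strictly larger range, even for finite type (Remark \ref{Example}).
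\item The estimates are optimal on each individual domain. For $\theta=0$, \eqref{Star} says exactly that $\sigma\le1/m_q$.
\end{itemize}

One would like to have (ii) with no hypothesis at all, reading $1/\infty=0$. By (iv) this is true for smooth convex domains in $\C^2$. It is false in all higher dimensions, and the smoothness assumption cannot be dropped either. For $n\ge3$ put $p_n:=\frac{4(n-1)}{n-2}$. We say that \emph{the gain $\sigma$ fails} on $\Omega$ if, for each of the pairs
\[
(X,Y)=(H^{s,p},H^{s+\sigma,p}),\quad(\Co^s,\Co^{s+\sigma}),\quad(C(\overline\Omega),\Co^\sigma),\qquad s\in\R,\ p_n<p<\infty,
\]
some $\dbar$-closed $(0,1)$-form $f\in X$ admits no solution $u\in Y$ of $\dbar u=f$.

\begin{thm}\label{Counter}
Let $n\ge3$.
\begin{enumerate}[(i)]
\item There is a bounded smooth convex domain in $\C^n$, strongly convex except along one circle, on which the gain $0$ fails. In particular some $\dbar$-closed $(0,1)$-form that is continuous on $\overline\Omega$ has no bounded solution.
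\item For every integer $m\ge2$ there is a bounded convex domain in $\C^n$ with $\tau_n\le C\delta^{1/m}$ and with $C^{m-1,\alpha}$ boundary for all $\alpha<1$, on which the gain $1/m$ fails.
\end{enumerate}
\end{thm}

In $\C^2$, on the other hand, the sup-norm estimate is always true.

\begin{thm}\label{Sup}
Let $\Omega\subset\C^n$ be a bounded convex domain with $C^3$ boundary. For every $\dbar$-closed $f\in L^\infty(\Omega;\wedge^{0,n-1})$ there is a solution of $\dbar u=f$ with $\|u\|_{L^\infty}\le C_\Omega\|f\|_{L^\infty}$.
\end{thm}

Theorem \ref{Sup} answers Problem 6.4.1 of \cite{List} affirmatively. Theorem \ref{Counter} (i) shows that the $L^p$ estimates on smooth convex domains asked for in Problem 6.3.2 of \cite{List} fail for $p>p_n$.

\medskip
Our operators do not use the Diederich--Forn\ae ss support function. We insert into the Berndtsson--Andersson formula \cite{BA} a weight built from $n$ supporting half-spaces at each point of $\Omega$. This weight exists on every convex domain and decays faster than any power of the anisotropic distance. Weighted formulas with other weights appear in \cite{Cum,CD}, and such systems of half-spaces are familiar from the minimal bases of \cite{Yu,Hef,NP}. Smoothness of the boundary enters through one local comparison, Lemma \ref{Compare}, which needs no type condition. To pass from weighted $L^p$ bounds to all orders $s$, we use Rychkov's extension operator \cite{Ry} and its commutator with $\dbar$, as in \cite{Yao}, but only to reduce to forms with harmonic coefficients. These are then decomposed by dilations, which commute with $\dbar$.

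The argument gives a stronger statement in Triebel--Lizorkin spaces, and it covers rough boundaries.

\begin{thm}\label{Strong}
Operators $\Hc_q$ satisfying Theorem \ref{Main} (i) exist on every bounded convex domain $\Omega$. Let $1\le q\le n-1$, $1\le p\le r\le\infty$ and $\theta=\frac1p-\frac1r$. Then
\[
\Hc_q:\Fs^s_{p,\infty}(\Omega;\wedge^{0,q})\to\Fs^{s+\sigma}_{r,t}(\Omega;\wedge^{0,q-1})\qquad\text{for all }s\in\R,\ t>0,
\]
in each of the following cases:
\begin{enumerate}[(a)]
\item $b\Omega\in C^\infty$, $\sigma\ge0$, $(\sigma,\theta)\ne(0,0)$, and \eqref{Star} holds;
\item $b\Omega\in C^{m-1,1}$ and $\tau_n\le C\delta^{1/m}$ for an integer $m\ge2$, $\sigma\ge0$, and \eqref{Star} holds;
\item $p=r=1$, $\sigma\ge0$, and \eqref{Star} holds;
\item $b\Omega\in C^\infty$, $p=r$ and $\sigma<0$;
\item $b\Omega\in C^3$, $q=n-1$, $p=r$ and $\sigma=0$.
\end{enumerate}
Conversely, suppose that for one $s$ every $\dbar$-closed $(0,q)$-form in $\Fs^s_{p,1}(\Omega)$ has a solution in $\Fs^{s+\sigma}_{r,\infty}(\Omega)$. Then \eqref{Star} holds. No boundary regularity is needed for this.
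\end{thm}

Case (b) gives the gain $1/m$ on $C^{m-1,1}$ domains. By Theorem \ref{Counter} (ii) this regularity is sharp when $n\ge3$. For the case $m=2$ see the work of Gong--Lanzani \cite{GL} and Yao \cite{Yao2}.

\begin{rem}[A larger $L^p$ range]\label{Example}
Let $\Omega=\{|z_1|^2+|z'|^m<1\}$, where $z'=(z_2,\dots,z_n)$ and $m\ge4$ is even. Then $m_q=m$ for $q<n$. The Hessian of $|z'|^m$ is comparable to $|z'|^{m-2}$ times the identity, so $\tau_2\approx\dots\approx\tau_n\approx\min(\delta^{1/m},\delta^{1/2}|z'|^{1-m/2})$. Hence \eqref{Star} with $\sigma\ge0$ is equivalent to $m\sigma+(2m+2n-2)\theta\le1$. The number $2m+2n-2$ is smaller than $r_q$ by $(n-q-1)(m-2)$.
\end{rem}

We recall what was known beyond finite type. On smooth convex domains in $\C^2$, Polking \cite{Pol} proved $L^p$ estimates for $1<p<\infty$, Range \cite{Ran} proved H\"older and BMO estimates, and Wu \cite{Wu} proved Sobolev and higher order H\"older estimates. Sup-norm estimates were known for special classes of infinite type; see \cite{FLZ,Kh}. Chaumat--Chollet \cite{CC} obtained H\"older estimates on arbitrary convex compact sets, with a loss of derivatives depending on $n-q$. For $p=2$, Zimmer \cite{Zim} and Sarkar \cite{Sar} derived subelliptic estimates on nonsmooth domains from the bound $\tau_n\lesssim\delta^{1/m}$, and \cite{Sar} contains a converse. Our test forms for the necessity of \eqref{Star} are modeled on those of Fu--Straube \cite{FuS}.

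Smooth pseudoconvex domains without sup-norm or $L^p$ estimates were found by Sibony \cite{Sib}, Berndtsson \cite{Ber} and Forn\ae ss--Sibony \cite{FS}. Recently Du \cite{Du} gave an example of finite type without sup-norm estimates. None of these domains is convex. From \cite{Sib,Ber} we take the device of multiplying by a high power of a Hartogs variable. Our obstruction is different: it comes from the overlap of many thin plates at the vertex of a light cone, a geometry known from Bergman projections on tube domains \cite{BB}. The proof of Theorem \ref{Sup} applies Stokes' theorem to Henkin's kernel, as Henkin did on the bidisc (see \cite{FLZ}).

Some endpoint questions are left open. On smooth domains with $m_q=\infty$ we do not decide the case $(\sigma,\theta)=(0,0)$ when $q=1$, $n\ge3$ and $1<p\le p_n$, or when $2\le q\le n-2$ and $p>1$. Theorem \ref{Sup} does not cover the $C^1$ boundaries considered in \cite[Problem 3]{FK}.

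\medskip
In Section \ref{SecKernel} we construct the kernel, and in Section \ref{SecEst} we estimate it. Section \ref{SecSpace} treats function spaces and harmonic forms. Theorems \ref{Main} and \ref{Strong} are proved in Section \ref{SecProof}, and Theorem \ref{Counter} in Section \ref{SecCounter}. Section \ref{SecTop} deals with $(0,n-1)$-forms and contains the proof of Theorem \ref{Sup}.

We write $x\lesssim y$ for $x\le Cy$, where $C$ may depend on $\Omega$ and on fixed exponents, and $x\approx y$ when $x\lesssim y\lesssim x$. The ball of radius $\rho$ about $0$ is $\B_\rho$, real derivatives are denoted by $D^\alpha$, and $\|\cdot\|_p$ is the norm of $L^p(\Omega)$.

\section{The Construction of a Weighted Homotopy Formula}\label{SecKernel}

We may assume $0\in\Omega$. Let $\mu$ be the Minkowski functional of $\Omega$. Put $\varrho:=\chi_0(\mu)$, where $\chi_0$ is smooth and convex, constant near $0$, and $\chi_0(t)=t-1$ for $t\ge\frac12$. Then $\varrho$ is convex on $\C^n$ and as regular as $b\Omega$, and $-\varrho\approx1-\mu\approx\delta$ in $\Omega$.

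For $\zeta\in\Omega$ let $\Omega_\zeta^\circ$ be the compact set of $\C$-linear functionals $\ell$ with $\re\ell(z-\zeta)\le1$ for all $z\in\Omega$. We define
\[
|v|_\zeta:=\max_{\ell\in\Omega_\zeta^\circ}|\ell(v)|,\qquad A(z,\zeta):=1+|z-\zeta|_\zeta,\qquad V(\zeta,\rho):=\prod_{j=1}^n\min(\tau_j(\zeta),\rho)^2.
\]
By the Hahn--Banach theorem, the closed unit ball of $|\cdot|_\zeta$ is
\[
P_\zeta=\{v:\zeta+\lambda v\in\overline\Omega\text{ for all }\lambda\in\C,\ |\lambda|\le1\}.
\]

\begin{lem}\label{Geom}
Let $z,\zeta\in\Omega$ and $v\in\C^n$.
\begin{enumerate}[(i)]
\item $(1-|z-\zeta|_\zeta)|v|_z\le|v|_\zeta\le A(z,\zeta)|v|_z$. In particular $\delta(z)\le A(z,\zeta)\delta(\zeta)$.
\item There are $\ell_1^\zeta,\dots,\ell_n^\zeta\in\Omega_\zeta^\circ$ such that $|v|_\zeta\le n\max_j|\ell_j^\zeta(v)|$.
\item There are unitary coordinates, called adapted to $\zeta$, in which $|v|_\zeta\approx\max_j|v_j|/\tau_j(\zeta)$. Hence $|P_\zeta\cap\B_\rho|\approx V(\zeta,\rho)$.
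\item If $\varrho\in C^1$, then $|d\varrho_\zeta(v)|\le|\varrho(\zeta)||v|_\zeta$ and $\varrho(\zeta+v)\ge(1+|v|_\zeta)\varrho(\zeta)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The triangle inequality gives $(1-|z-\zeta|_\zeta)P_\zeta\subset P_z$ when $|z-\zeta|_\zeta<1$. If $v\in P_z$ and $\ell\in\Omega_\zeta^\circ$, then $\re\ell(z+\lambda v-\zeta)\le1$ for $|\lambda|\le1$, so $|\ell(v)|\le A(z,\zeta)$.

(ii) Choose an $n$-tuple in $\Omega_\zeta^\circ$ that maximizes $|\det|$. By Cramer's rule every $\ell\in\Omega_\zeta^\circ$ is a combination of it with coefficients of modulus at most $1$.

(iii) Diagonalize the Hermitian form $\sum_j|\ell_j^\zeta|^2$. By the min-max principle the semi-axes of its unit ellipsoid are comparable to the $\tau_j(\zeta)$.

(iv) Both claims follow from $\varrho(\zeta+v)\ge\varrho(\zeta)+d\varrho_\zeta(v)$, whose left side is nonpositive for $v\in P_\zeta$.
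\end{proof}

Choose a maximal family of points $y\in\Omega$ for which the sets $y+\frac1{20}P_y$ are disjoint. By Lemma \ref{Geom} (i), the sets $y+\frac18P_y$ cover $\Omega$, and $|\cdot|_\zeta\approx|\cdot|_y$ for $\zeta\in y+\frac12P_y$. Comparing volumes, we see that the sets $y+\frac12P_y$ form a locally finite family of bounded overlap. So there is a smooth partition of unity $(\chi_y)$ on $\Omega$ with $\chi_y$ supported in $y+\frac12P_y$ and $|d\chi_y(v)|\lesssim|v|_y$.

Let $\Gamma(w):=\exp(\sqrt2-\sqrt{2+w})$. We have $\Gamma(0)=1$. On $\{\re w\ge-\frac32\}$ the function $\Gamma$ and its derivatives decrease faster than any power of $|w|$, and $(1-\Gamma(w))/w$ is bounded. For $z\in\Omega$ and $\zeta\in y+\frac12P_y$, the numbers $w_j:=\ell_j^y(\zeta-z)$ lie in this half-plane. We define
\[
Q^y:=\sum_{j=1}^n\frac{1-\Gamma(w_j)}{w_j}\prod_{i<j}\Gamma(w_i)\,d\ell_j^y(\zeta),\qquad Q=\sum_{j=1}^nQ_j\,d\zeta_j:=\sum_y\chi_y(\zeta)Q^y .
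\]
Then $Q$ is smooth on $\Omega\times\Omega$ and holomorphic in $z$. By telescoping,
\[
G:=1-\sum_jQ_j(\zeta_j-z_j)=\sum_y\chi_y(\zeta)\prod_j\Gamma(\ell_j^y(\zeta-z)),\qquad\text{so }|G|\lesssim_LA^{-L}\text{ for all }L.
\]
Since $\dbar Q=\sum_y\dbar\chi_y\wedge Q^y$, the coefficient of $d\bar\zeta_i\wedge d\zeta_j$ in $\dbar Q$ is $O(\tau_i^{-1}\tau_j^{-1})$ in coordinates adapted to $\zeta$. Therefore $|(\dbar Q)^k|\lesssim(\tau_1\cdots\tau_k)^{-2}$, with the $\tau_j$ evaluated at $\zeta$.

Let $b:=\sum_j(\bar\zeta_j-\bar z_j)d\zeta_j$. The Berndtsson--Andersson kernel for $Q$ and the function $x\mapsto x^{n+1}$ is
\[
K:=\sum_{k=0}^{n-1}c_{n,k}\,G^{n+1-k}\,\frac{b\wedge(\dbar Q)^k\wedge(\dbar b)^{n-1-k}}{|\zeta-z|^{2n-2k}},\qquad\dbar=\dbar_{z,\zeta},
\]
with universal constants $c_{n,k}$. Let $K_{q-1}$ be its part of degree $(0,q-1)$ in $z$, and set $\Kc_qf(z):=\pm\int_\Omega K_{q-1}(z,\cdot)\wedge f$ with the signs of Koppelman's formula. The form $K_{q-1}$ contains exactly $n-q$ differentials $d\bar\zeta_j$, so only $k\le n-q$ contributes to it. Thus for every $L$,
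\begin{equation}\label{KBound}
|K_{q-1}|\lesssim_LA^{-L}\Mc,\qquad\Mc(z,\zeta):=\sum_{k=0}^{n-q}\frac{|z-\zeta|^{1-2(n-k)}}{(\tau_1(\zeta)\cdots\tau_k(\zeta))^2}.
\end{equation}

\begin{lem}\label{Kopp}
If $1\le q\le n-1$ and $f\in C^\infty(\overline\Omega;\wedge^{0,q})$, then $f=\dbar\Kc_qf+\Kc_{q+1}\dbar f$ in $\Omega$.
\end{lem}
\begin{proof}
For compactly supported $f$ this is the weighted Koppelman formula \cite[Theorem 1]{BA}. Indeed its projection kernel is a multiple of $G(\dbar Q)^n$, which contains no $d\bar z_j$ and so does not act on forms of degree $q\ge1$.

In general apply the formula to $\varphi_if$, where $\varphi_i\in C_c^\infty(\Omega)$ equals $1$ on $\{\delta>1/i\}$ and $|\nabla\varphi_i|\lesssim i$. For $z$ in a compact set we have $A\gtrsim1/\delta(\zeta)$. By \eqref{KBound} the kernels then vanish to infinite order as $\zeta\to b\Omega$, and we may let $i\to\infty$.
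\end{proof}

All the positive statements of Theorem \ref{Strong} will follow from one weighted inequality.

\begin{thm}[Weighted estimates for $\Kc_q$]\label{Weighted}
In each of the cases (a)--(e) of Theorem \ref{Strong},
\begin{equation}\label{WEst}
\|\delta^{a-\sigma}\Kc_qf\|_r\lesssim_a\|\delta^af\|_p\qquad\text{for all }a>\max(0,\sigma).
\end{equation}
\end{thm}

\section{Estimates via Inscribed Discs}\label{SecEst}

In this section $1\le q\le n-1$ is fixed and $\tau:=\tau_{n-q+1}$. Note that $\Theta_{q,\theta}(\zeta)=\tau V(\zeta,\tau)^{-\theta}$.

\begin{lem}\label{Type}
\begin{enumerate}[(i)]
\item If $b\Omega\in C^{1,1}$, then $\tau_2\gtrsim\delta^{1/2}$.
\item If $b\Omega\in C^\infty$ and $\sigma>0$, then $\tau\lesssim\delta^\sigma$ if and only if $\sigma\le1/m_q$.
\item In the cases (a)--(e) we have $\theta\le\frac1{2n+2}$ and $\sigma+2n\theta<1$. In case (a) we have $m_q<\infty$.
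\end{enumerate}
\end{lem}
\begin{proof}
(i) If $\partial\varrho_\zeta(v)=0$, then $\varrho(\zeta+v)\le\varrho(\zeta)+C|v|^2$.

(ii) Suppose that $\zeta_0\in b\Omega$, $\dim_\C H=q$, and $\varrho(\zeta_0+v)=O(|v|^m)$ for $v\in H$. By homogeneity $\varrho((1-t)(\zeta_0+v))\le-t+C|v|^m$ for small $t$ and $v$. So $\tau\gtrsim\delta^{1/m}$ at the points $(1-t)\zeta_0$, which proves necessity.

Now let $m=m_q<\infty$. By compactness, the Taylor polynomials of degree $m$ of the functions $H\ni v\mapsto\varrho(\zeta+v)-\varrho(\zeta)$ have norms bounded below, for all $H$ and all $\zeta$ near $b\Omega$. If $H\cap\B_t\subset P_\zeta$ and $t\le1$, this function is bounded by $|\varrho(\zeta)|$ on $H\cap\B_t$, by Lemma \ref{Geom} (iv). Hence $t^m\lesssim\delta(\zeta)+t^{m+1}$. It follows that $t^m\lesssim\delta(\zeta)$ for all such $t$ below a fixed constant, and so $\tau\lesssim\delta^{1/m}$.

(iii) In the cases (a) and (b), take $\zeta_0\in b\Omega$ of maximal modulus. Since $\Omega\subset\B_{|\zeta_0|}$, part (i) gives $\tau_2\approx\tau_n\approx\delta^{1/2}$ on the segment $[0,\zeta_0)$. There \eqref{Star} forces $2\sigma+(2n+2)\theta\le1$. In case (c), $\tau_2\gtrsim\delta^{1/2}$ along a radius of $\B_{\delta(0)}$ that ends on $b\Omega$, so $\sigma\le\frac12$. The cases (d) and (e) are trivial. Finally $V\lesssim\delta^2$, so \eqref{Star} gives $\tau\lesssim\delta^{\sigma+2\theta}$. In case (a) we conclude from (ii) that $m_q<\infty$.
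\end{proof}

We compare $\Mc$ with the model kernel
\[
W(z,\zeta):=\frac{\omega(z,\zeta)}{A(z,\zeta)^{8n+1}V(\zeta,|z-\zeta|)},\qquad\omega(z,\zeta):=\min\Big(\frac{|z-\zeta|}{\tau(\zeta)},\frac{\tau(\zeta)}{|z-\zeta|}\Big)^{\frac1{n+1}}.
\]

\begin{lem}\label{Model}
Let $0\le\theta\le\frac1{2n+2}$ and $\gamma:=\frac1{1-\theta}$. Then $A^{-8n-1}\Mc^\gamma\lesssim\Theta_{q,\theta}(\zeta)^\gamma W$. Moreover $\int_\Omega W(z,\zeta)\,dz\lesssim1$.
\end{lem}
\begin{proof}
Write $\rho=|z-\zeta|$ and $V(\rho)=V(\zeta,\rho)$. For $k\le n-q$ we have $V(\rho)\le(\tau_1\cdots\tau_k)^2\min(\tau,\rho)^2\rho^{2(n-k-1)}$. Hence $\Mc\lesssim\rho\min(1,\tau/\rho)^2/V(\rho)$. Next, $V(\rho)\ge\min(1,\rho/\tau)^{2n}V(\tau)$ and $1-2n\theta\ge\frac1{n+1}$. So $\Mc\lesssim\Theta_{q,\theta}\,\omega\,V(\rho)^{\theta-1}$, and the first claim follows because $\omega\le1\le\gamma$.

The set $\{z:A\le\Lambda,\ |z-\zeta|\le\rho\}$ has volume $\lesssim\Lambda^{2n}V(\rho)$. Summing over dyadic $\Lambda\ge1$ and dyadic $\rho$ gives the second claim.
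\end{proof}

The integral in $\zeta$ is harder, because we must compare the sets $P_\zeta$ at different points. Fix $z\in\Omega$ and $0<\eps\le1$, and put
\[
\Omega^\eps:=\{\eps\le-\varrho<2\eps\},\qquad P^*:=\{v:\varrho(z+\lambda v)\le\eps\text{ for all }|\lambda|\le1\}.
\]
The set $P^*$ is convex and balanced.

\begin{lem}\label{Compare}
Let $b\Omega\in C^{M-1,1}$ with $M\ge2$, and put $\eps_*:=\eps^{1/M}$. Let $\zeta\in\Omega^\eps$, $A=A(z,\zeta)$ and $R\ge\max(\eps_*,|z-\zeta|)$. Then
\[
P^*\subset3A\,P_\zeta\qquad\text{and}\qquad\frac{\eps_*}R\,(P_\zeta\cap\overline\B_R)\subset C_MA\,P^*.
\]
\end{lem}
\begin{proof}
The point $y=\zeta+\frac{\zeta-z}{2A}$ lies in $\zeta+\frac12P_\zeta$, so $\varrho(y)\le-\eps/2$. We have $\zeta=(1-\beta)y+\beta z$ with $\beta=\frac1{2A+1}\in[\frac1{3A},\frac13]$. For $v\in P^*$ and $|\lambda|\le1$, convexity gives $\varrho(\zeta+\beta\lambda v)\le-(1-\beta)\frac\eps2+\beta\eps\le0$. This proves the first inclusion.

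Let $t=\eps_*/R\le1$ and $v\in P_\zeta\cap\overline\B_R$. Consider
\[
g(x,\lambda):=\varrho\big(z+tx(\zeta-z)+t\lambda v\big),\qquad0\le x\le1,\quad|\lambda|\le1.
\]
If $x\ge\frac12$ and $|\lambda|\le\frac12$, the argument of $\varrho$ is $y'=(1-tx)z+tx(\zeta+\frac\lambda xv)$. This point lies in $\overline\Omega$, and $|y'-\zeta|_\zeta\le A$. By Lemma \ref{Geom} (iv), $|g|\le4A\eps$ on this smaller box.

By Taylor's formula, $g$ differs on the whole box from a polynomial of degree less than $M$ by $O((tR)^M)=O(\eps)$. All norms on such polynomials are equivalent, so $|g|\le C_MA\eps$ on the whole box, where we may take $C_M\ge1$. Setting $x=0$ and using convexity together with $\varrho(z)<0$, we get $tv/(C_MA)\in P^*$.
\end{proof}

\begin{lem}\label{Layer}
In the cases (a) and (b), $\int_{\Omega^\eps}W(z,\zeta)\,d\zeta\lesssim1$ uniformly in $z$ and $\eps$. On any bounded smooth convex domain this integral is $\lesssim_\beta\eps^{-\beta}$ for every $\beta>0$.
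\end{lem}
\begin{proof}
We take $M=m$ in case (b), and $M$ large otherwise. For $\Lambda\in\{1,2,4,\dots\}$ and $\rho\in\{2^i\eps_*:i\in\mathbb Z\}$ let
\[
X_{\Lambda,\rho}:=\{\zeta\in\Omega^\eps:\Lambda\le A(z,\zeta)<2\Lambda,\ \rho/2<|z-\zeta|\le\rho\}.
\]
Put $R=\max(\eps_*,\rho)$. For $\zeta\in X_{\Lambda,\rho}$ the vector $(\zeta-z)/(2\Lambda)$ lies in $P_\zeta\cap\overline\B_R$. By the second inclusion of Lemma \ref{Compare},
\[
|X_{\Lambda,\rho}|\lesssim(\Lambda^2R/\eps_*)^{2n}|P^*\cap\B_\rho|.
\]
By the first inclusion, $|P^*\cap\B_\rho|\lesssim\Lambda^{2n}V(\zeta,\rho)$ for every $\zeta\in X_{\Lambda,\rho}$. Therefore
\begin{equation}\label{Piece}
\int_{X_{\Lambda,\rho}}W\,d\zeta\lesssim\Lambda^{-2n-1}\max(1,\rho/\eps_*)^{2n}\sup_{X_{\Lambda,\rho}}\omega.
\end{equation}

\emph{The terms $\rho\le\eps_*$ in the cases (a) and (b).} Here $\tau(\zeta)\lesssim\eps_*$, provided that $M\ge m_q$ in case (a). Let $\tau^*$ be the largest radius of a $q$-dimensional complex ball about $0$ in $P^*$. Lemma \ref{Compare} with $R=\eps_*$ gives $\Lambda^{-1}\tau^*\lesssim\tau(\zeta)\lesssim\Lambda\tau^*$. So $\omega\lesssim\Lambda\min(\rho/\tau^*,\tau^*/\rho)^{1/(n+1)}$, and the sum of \eqref{Piece} over these $\rho$ and all $\Lambda$ is bounded.

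\emph{The terms $\rho>\eps_*$.} In case (b) we have $|z-\zeta|\le A\tau_n(\zeta)\lesssim\Lambda\eps_*$. Only $\rho\lesssim\Lambda\eps_*$ occurs, and the sum is $\lesssim\sum_\Lambda\Lambda^{-1}$. In case (a) only $\rho\lesssim1$ occurs, and $\omega\lesssim(\eps^{1/m_q}/\eps_*)^{1/(n+1)}$. The sum is then $\lesssim\eps^{-2n/M}\eps^{(1/m_q-1/M)/(n+1)}$, which is bounded if $M$ is large.

\emph{General smooth domains.} Since $\tau\ge\delta$, we have $\omega\lesssim\min(1,\rho/\eps)^{1/(n+1)}$. The sum of \eqref{Piece} is therefore $\lesssim\log(2/\eps)+\eps^{-2n/M}$, and $M$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Weighted}]
Let $\gamma=\frac1{1-\theta}$. We claim that for some $L$,
\begin{equation}\label{Schur}
\sup_\zeta\int_\Omega A^{-L}\big(\delta(\zeta)^{-\sigma}\Mc\big)^\gamma dz<\infty,\qquad\sup_{z,\eps}\int_{\Omega^\eps}A^{-L}\big(\delta(\zeta)^{-\sigma}\Mc\big)^\gamma d\zeta<\infty,
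\end{equation}
where in case (c) only the first bound is claimed. Condition \eqref{Star} holds in all five cases, since $\Theta_{q,0}\lesssim1$. So the first bound follows from Lemmas \ref{Type} (iii) and \ref{Model}. The second follows from Lemmas \ref{Model} and \ref{Layer} in the cases (a), (b) and (d), where in (d) we take $\beta=-\sigma$. In case (e) it is Lemma \ref{TopLayer} below.

By \eqref{KBound} and $\delta(z)\le A\delta(\zeta)$,
\[
\delta(z)^{a-\sigma}|K_{q-1}|\,\delta(\zeta)^{-a}\lesssim\min\Big(\frac{\delta(z)}{\delta(\zeta)},\frac{\delta(\zeta)}{\delta(z)}\Big)^{a-\sigma}A^{-L}\delta(\zeta)^{-\sigma}\Mc.
\]
The first factor on the right allows us to sum over the layers $\Omega^{2^{-j}}$. So this kernel has bounded $L^\gamma$ norm in each variable, uniformly in the other. Schur's test \cite[Section 3]{Yao} then gives boundedness from $L^p$ to $L^r$, since $\frac1r=\frac1p+\frac1\gamma-1$. When $p=r=1$ only the integral in $z$ is needed.
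\end{proof}

\section{Function Spaces and Forms with Harmonic Coefficients}\label{SecSpace}

Spaces on $\Omega$ are defined by restriction from $\C^n$. A bounded convex domain is Lipschitz. We have $H^{s,p}=\Fs^s_{p,2}$ for $1<p<\infty$, $\Co^s=\Fs^s_{\infty,\infty}$, and $\Ss'(\Omega)=\bigcup_s\Fs^s_{1,\infty}(\Omega)$. The spaces $\Fs^s_{p,t}$ increase with $t$, and $\Fs^{s+1}_{p,\infty}\subset\Fs^{s+\sigma}_{r,t}$ if $p\le r$ and $\sigma+2n\theta<1$. See \cite[Section 4]{Yao} and \cite{Tr}.

Fix a radial $\eta\in C_c^\infty(\B_1)$ with $\eta\ge0$ and $\int\eta=1$, and put $\eta_\eps:=\eps^{-2n}\eta(\cdot/\eps)$. We use four known facts, valid for $1\le p\le\infty$.
\begin{enumerate}[(F1)]
\item Let $\Ec$ be Rychkov's extension operator, cut off so that all extensions are supported in a fixed ball. Let $\Bc_q$ be the Bochner--Martinelli operator, so that $g=\dbar\Bc_qg+\Bc_{q+1}\dbar g$ for compactly supported currents $g$. Then $T_qf:=(\Bc_q\Ec f)|_\Omega$ is bounded from $\Fs^s_{p,\infty}$ to $\Fs^{s+1}_{p,\infty}$, and from $H^{s,p}$ to $H^{s+1,p}$ if $1<p<\infty$. See \cite{Ry} and \cite[Lemma 6.1]{Yao}.
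\item If $k\ge0$ is an integer, $k>s$ and $t>0$, then $\|g\|_{\Fs^s_{p,t}(\Omega)}\lesssim\sum_{|\alpha|\le k}\|\delta^{k-s}D^\alpha g\|_p$. See \cite[Corollary 5.5 (ii)]{Yao}.
\item If $\beta>0$, then $\big\|\sup_{j\ge0}2^{-j\beta}|\eta_{2^{-j}}*g|\big\|_{L^p(\C^n)}\lesssim\|g\|_{\Fs^{-\beta}_{p,\infty}(\C^n)}$. This follows from Peetre's maximal inequality \cite[Section 2.3.6]{Tr}.
\item If $0<\beta<k$ with $k$ an integer, and $\varphi\in C_c^\infty(\Omega)$, then $|\langle g,\varphi\rangle|\lesssim\|g\|_{\Fs^{-\beta}_{p,\infty}(\Omega)}\|\varphi\|_{p'}^{1-\beta/k}\|\varphi\|_{W^{k,p'}}^{\beta/k}$. This follows from the duality of Besov spaces and real interpolation.
\end{enumerate}

We call a form \emph{harmonic} if its coefficients are harmonic in $\Omega$. If $h$ is harmonic, then $D^\alpha h(z)=\eta_\eps*D^\alpha h(z)$ for $\eps<\delta(z)$. Choosing $\eps$ dyadic and comparable to $\delta(z)$, we get from (F3) that
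\begin{equation}\label{Harm}
\|\delta^{L-s}D^\alpha h\|_p+\sup_{e^{-1}\Omega}|D^\alpha h|\lesssim\|h\|_{\Fs^s_{p,\infty}(\Omega)},\qquad|\alpha|\le L,\quad L>s.
\end{equation}

Let $S_t$ be the pullback of forms by $z\mapsto e^{-t}z$. These operators form a group, commute with $\dbar$ and preserve harmonicity. If $h$ is defined on $\Omega$, then $S_th$ is defined on $e^t\Omega$. Since $\delta\approx1-\mu$,
\begin{equation}\label{Dil}
\delta(e^{-t}z)\approx\delta(z)+t\qquad\text{for }z\in\Omega,\ 0\le t\le1.
\end{equation}

By \cite[Chapter VI, Section 3.2]{St} there is a bounded, rapidly decreasing function $\psi$, supported in $[2,\infty)$, with $\int\psi=1$ and $\int t^k\psi(t)\,dt=0$ for $k\ge1$. All moments of $\tilde\psi(t):=\psi(t)-\frac12\psi(t/2)$ vanish. Put $\eps_j=2^{-j}$, and for harmonic $h$ define
\[
h_0:=\int\psi(t)S_{t-1}h\,dt,\qquad h_j:=\int\tilde\psi(t)S_{\eps_j(t-1)}h\,dt\quad(j\ge1).
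\]
Each $h_j$ is harmonic in a neighborhood of $\overline\Omega$, and $(\dbar h)_j=\dbar h_j$. The partial sums of $\sum_jS_{\eps_j}h_j$ are $\int\psi(t)S_{\eps_jt}h\,dt$, so this series converges to $h$ locally uniformly.

Fix $c>0$ so small that $e^{-\eps}y\in\Omega$ and $\delta(e^{-\eps}y)\approx\delta(z)+\eps$ whenever $z\in\Omega$, $0<\eps\le1$ and $|y-z|\le c\eps$. For a harmonic $(0,q)$-form $h$ with $1\le q\le n-1$ we define
\begin{equation}\label{DefR}
\Rc_qh:=\sum_{j=0}^\infty u_j,\qquad u_j:=\eta_{c\eps_j}*S_{\eps_j}\Kc_qh_j .
\end{equation}

\begin{prop}\label{Transfer}
Suppose that \eqref{WEst} holds and $p\le r$. Let $s\in\R$, $t>0$, and let $h\in\Fs^s_{p,\infty}(\Omega;\wedge^{0,q})$ be harmonic. Then \eqref{DefR} converges in $L^1_{\rm loc}(\Omega)$, and $\|\Rc_qh\|_{\Fs^{s+\sigma}_{r,t}}\lesssim\|h\|_{\Fs^s_{p,\infty}}$.
\end{prop}
\begin{proof}
Assume $\|h\|_{\Fs^s_{p,\infty}}=1$. Choose in turn an integer $k>\max(0,s+\sigma)$, a number $a>\max(0,\sigma,k-s)$, and an integer $L>\max(0,a+s)$. Put $c_j:=\eps_j^{-a-s}\|\delta^ah_j\|_p$. We first show that $\|(c_j)\|_{\ell^p}\lesssim1$.

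By \eqref{Harm} we have $c_0\lesssim1$, and $g:=\delta^{L-s}\sum_{|\alpha|\le L}|D^\alpha h|$ satisfies $\|g\|_p\lesssim1$. As its moments vanish, $\tilde\psi$ has an integrable $L$-fold primitive $\psi_L$ supported in $[2,\infty)$. The generator of $S_t$ is a first order differential operator with polynomial coefficients. Integrating by parts $L$ times we obtain, for $j\ge1$,
\[
|h_j(z)|\lesssim\eps_j^L\int_2^\infty|\psi_L(x)|\,(\delta^{s-L}g)\big(e^{-\eps_j(x-1)}z\big)\,dx.
\]
If $\eps_j(x-1)>1$, the last factor is bounded, by \eqref{Harm}. Otherwise the map $z\mapsto y=e^{-\eps_j(x-1)}z$ has Jacobian $\approx1$, and $\delta(y)\gtrsim\delta(z)+\eps_j$ by \eqref{Dil}. Minkowski's inequality gives
\[
c_j\lesssim\eps_j^{L-a-s}+\big\|(\eps_j/\delta)^{L-a-s}g\big\|_{L^p(\{\delta\gtrsim\eps_j\})}.
\]
The sum of $(\eps_j/\delta)^{L-a-s}$ over all $j$ with $\eps_j\lesssim\delta$ is bounded. Hence $\|(c_j)\|_{\ell^p}\lesssim1$.

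Now let $|\alpha|\le k$. We put the derivatives on the mollifier. By \eqref{WEst} and the choice of $c$, the functions
\[
g_j:=\eps_j^{k-a-s}(\delta+\eps_j)^{a-\sigma}|D^\alpha u_j|
\]
satisfy $\|g_j\|_r\lesssim c_j$. Moreover
\[
\delta^{k-s-\sigma}|D^\alpha u_j|=\Big(\frac\delta{\delta+\eps_j}\Big)^{k-s-\sigma}\Big(\frac{\eps_j}{\delta+\eps_j}\Big)^{a+s-k}g_j.
\]
Both exponents are positive, so the coefficients of $g_j$ have a bounded sum over $j$. By H\"older's inequality,
\[
\Big\|\delta^{k-s-\sigma}\sum_j|D^\alpha u_j|\Big\|_r\lesssim\|(c_j)\|_{\ell^r}\le\|(c_j)\|_{\ell^p}\lesssim1.
\]
The proposition now follows from (F2).
\end{proof}

Case (c) with $\sigma=0$ applies to every bounded convex domain. So $\Rc_q$ is defined on all harmonic forms in $\Ss'(\Omega;\wedge^{0,q})$. By the mean value property, $\eta_{c\eps_j}*S_{\eps_j}h_j=S_{\eps_j}h_j$ in $\Omega$. Set $\Rc_n:=0$. Applying Lemma \ref{Kopp} to each $h_j$ and summing, we get
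\begin{equation}\label{HomR}
h=\dbar\Rc_qh+\Rc_{q+1}\dbar h,\qquad\text{if }1\le q\le n-2,\text{ or if }q=n-1\text{ and }\dbar h=0.
\end{equation}

\section{Proof of Theorems \ref{Main} and \ref{Strong}}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{Strong}]
For $f\in\Ss'(\Omega;\wedge^{0,q})$ let
\[
\Pi f:=f-\dbar T_qf-T_{q+1}\dbar f=\big(\Bc_{q+1}(\dbar\Ec f-\Ec\dbar f)\big)\big|_\Omega .
\]
The commutator $\dbar\Ec f-\Ec\dbar f$ vanishes in $\Omega$, so $\Pi f$ is harmonic. The operator $\Pi$ commutes with $\dbar$, vanishes on $(0,n)$-forms, and is bounded on $\Fs^s_{p,\infty}$ by (F1). In particular $\Pi f$ is closed when $q=n-1$. We define
\[
\Hc_q:=T_q+\Rc_q\Pi .
\]
The homotopy formula follows from \eqref{HomR}. In the cases (a)--(e), the term $\Rc_q\Pi$ is bounded as claimed by Theorem \ref{Weighted} and Proposition \ref{Transfer}. So is $T_q$, by (F1) and Lemma \ref{Type} (iii).

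We turn to the converse. By the open mapping theorem, every closed $f$ has a solution with $\|u\|_{\Fs^{s+\sigma}_{r,\infty}}\lesssim\|f\|_{\Fs^s_{p,1}}$. Fix $\zeta\in\Omega$, and use coordinates $z=(z',z'')\in\C^{n-q}\times\C^q$ that are centered at $\zeta$ and adapted to $\zeta$. All $\tau_j$ below are evaluated at $\zeta$, and we write $\tau=\tau_{n-q+1}$ and $V=V(\zeta,\tau)$.

Choose an integer $L>\max(0,s+\sigma)$, and a function $\chi\in C_c^\infty(\C^q)$ that equals $1$ on the unit ball. Put
\[
U(z):=(z_1/\tau_1)^L\prod_j\Gamma\big(\ell_j^\zeta(\zeta-z)\big),\qquad f:=U(z)\chi(z''/\tau)\,d\bar z_{n-q+1}\wedge\dots\wedge d\bar z_n.
\]
The function $U$ is holomorphic, so $\dbar f=0$. For every $N$ we have $|\partial^\alpha U|\lesssim A(z,\zeta)^{-N}\prod_j\tau_j^{-\alpha_j}$. Thus $|D^\alpha f|\lesssim\tau_1^{-|\alpha|}A^{-N}$, and $f$ vanishes unless $|z''|\lesssim\tau$. As $\delta(z)\le A\tau_1$, (F2) gives
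\[
\|f\|_{\Fs^s_{p,1}}\lesssim\tau_1^{-s}V^{1/p}.
\]

At the center, $\partial_{z_1}^LU=L!\,\tau_1^{-L}$. So for a small constant $c'>0$, the polydisc $\{|z_j|<c'\min(\tau_j,\tau)\}$ lies in $\Omega\cap\{|z''|<\tau\}$, and $\re\partial_{z_1}^LU\ge\frac12\tau_1^{-L}$ on it. Let $\varphi\ge0$ be a fixed bump function rescaled to this polydisc. There the equation $\dbar u=f$ gives $U=\sum_{j>n-q}\pm\partial_{\bar z_j}u^{(j)}$, where the $u^{(j)}$ are coefficients of $u$. For $j>n-q$ we have $\|D^\alpha\partial_{\bar z_j}\varphi\|_{r'}\lesssim\tau^{-1}\tau_1^{-|\alpha|}V^{1-1/r}$. By (F4) with $\beta=L-s-\sigma$,
\[
\tau_1^{-L}V\lesssim|\langle\partial_{z_1}^LU,\varphi\rangle|\le\sum_{j>n-q}|\langle\partial_{z_1}^Lu^{(j)},\partial_{\bar z_j}\varphi\rangle|\lesssim\tau_1^{-s}V^{1/p}\cdot\tau^{-1}\tau_1^{s+\sigma-L}V^{1-1/r}.
\]
This says $\tau V^{-\theta}\lesssim\delta(\zeta)^\sigma$, which is \eqref{Star}.
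\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
For $q=n$ we have $\Hc_n=T_n$, which gains one derivative by (F1). For $q\le n-1$ we use $\Fs^s_{p,1}\subset H^{s,p}\subset\Fs^s_{p,\infty}$ and $\Fs^s_{\infty,1}\subset\Co^s=\Fs^s_{\infty,\infty}$. Part (iii) is case (a) of Theorem \ref{Strong} together with the converse. Part (ii) follows from case (a) and Lemma \ref{Type} (ii), and part (iv) from the cases (d) and (e).

We also verify the claim made in the introduction. If $\sigma\ge0$ and $m_q\sigma+r_q\theta\le1$, then $1-2q\theta\ge0$, and Lemma \ref{Type} (i) and (ii) give
\[
\Theta_{q,\theta}\lesssim\delta^{(1-2q\theta)/m_q-(n-q+1)\theta}=\delta^{(1-r_q\theta)/m_q}\lesssim\delta^\sigma.\qedhere
\]
\end{proof}

\section{Counterexamples in Dimension at Least Three}\label{SecCounter}

Let $d=n-1\ge2$. We write points of $\C^n$ as $(z,w)$, with $z=x+iy\in\C^d$ and $w\in\C$. In this section $\lambda$ is a large parameter, and $X\lessapprox Y$ means $X\le C(\log\lambda)^CY$.

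Put $\kappa:=(\log\lambda)^2$. Let $\Xi$ be a maximal $\lambda^{-1/2}$-separated subset of the unit sphere in $\R^d$, so that $J:=\#\Xi\approx\lambda^{(d-1)/2}$. Fix $\chi\in C_c^\infty(\{|x|<2\})$ with $\chi=1$ for $|x|\le1$, and define
\[
v(z):=\chi(\kappa x)\sum_{\xi\in\Xi}e^{(\lambda+\kappa)\xi\cdot z}.
\]
Then $|v|+\lambda^{-1}|\nabla v|\lesssim Je^{\lambda|x|}$. On the support of $\dbar v$ we have $1\le\kappa|x|\le2$. There the terms of the sum hardly overlap:
\[
\sum_\xi|e^{(\lambda+\kappa)\xi\cdot z}|\le e^{2+\lambda|x|}\sum_\xi e^{-\frac12\lambda|x|\,|\xi-x/|x||^2}\lessapprox e^{\lambda|x|}.
\]
Consequently
\begin{equation}\label{dbarv}
|D^\alpha\dbar v|\lessapprox\lambda^{|\alpha|}e^{\lambda|x|}.
\end{equation}
Near $x=0$ all $J$ terms have the same size. Their frequencies lie just outside the ball of radius $\lambda$, so a holomorphic function of growth $e^{\lambda|x|}$ cannot cancel them.

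\begin{lem}\label{Obstruct}
Let $2\le p\le\infty$. For large $\lambda$, every holomorphic function $F$ on $\B_3\subset\C^d$ satisfies
\[
\|e^{-\lambda|x|}(v-F)\|_{L^p(\B_3)}\gtrapprox\lambda^{\frac{d-1}4-\frac dp}.
\]
\end{lem}
\begin{proof}
We may assume that the left side is at most $J$. Then the mean value inequality on balls of radius $1/\lambda$ gives $|F|\le\lambda^Ce^{\lambda|x|}$ on $\B_2$. We call a quantity negligible if it is $O(\lambda^{-k})$ for every $k$. Let $d\nu:=\mathbf 1_{|y|\le1}e^{-\kappa|y|^2}dy$, whose mass is $\|\nu\|\approx\kappa^{-d/2}$. Fix $x$ with $|x|\le1/\lambda$.

We claim that $\int F(x+iy)e^{-i(\lambda+\kappa)\xi\cdot y}d\nu(y)$ is negligible for each $\xi\in\Xi$. Write $y=t\xi+y'$ with $y'\perp\xi$ and $|t|\le T:=\sqrt{1-|y'|^2}$. The integrand with respect to $dt\,dy'$ is $g(it)$, where
\[
g(\zeta):=F(x+iy'+\zeta\xi)\,e^{-(\lambda+\kappa)\zeta+\kappa\zeta^2-\kappa|y'|^2}.
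\]
On the rectangle $\zeta=a+it$, $0\le a\le\frac12$, $|t|\le T$, we have $|g|\lesssim\lambda^Ce^{-\kappa(a-a^2+t^2+|y'|^2)}$. This is $O(\lambda^Ce^{-\kappa/4})$ on the three sides $a=\frac12$ and $t=\pm T$. The claim follows from Cauchy's theorem.

For distinct $\xi,\xi'\in\Xi$, the formula for the Fourier transform of a Gaussian gives
\[
\Big|\int e^{i(\lambda+\kappa)(\xi-\xi')\cdot y}d\nu\Big|\lesssim e^{-\lambda/(4\kappa)}+e^{-\kappa},
\]
which is negligible too. Let $E(y):=\sum_\xi e^{i(\lambda+\kappa)\xi\cdot y}$. Since $\chi(\kappa x)=1$ and $e^{(\lambda+\kappa)\xi\cdot x}\ge e^{-2}$, we conclude that
\[
\Big|\int(v-F)(x+iy)\overline{E(y)}\,d\nu\Big|\gtrsim J\|\nu\|,\qquad\int|E|^2d\nu\lesssim J\|\nu\|.
\]
By the Cauchy--Schwarz and H\"older inequalities, $\|(v-F)(x+i\,\cdot)\|_{L^p(|y|\le1)}\gtrapprox J^{1/2}$. It remains to take the $L^p$ norm over $|x|\le1/\lambda$.
\end{proof}

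\begin{prop}\label{Lift}
Let $\phi:\C^d\to[0,\infty)$ be convex with $\phi(0)=0$, and suppose that $\Omega=\{|w|^2+\phi(z)<1\}$ is bounded. Let $\sigma\ge0$. Suppose that there are a constant $C_0$ and a sequence of triples $(\lambda,R,N)$, with $\lambda\to\infty$, $0<R\le1$ and $N\in\mathbb N$, such that $NR\ge\lambda^{d+1}$, $RN^\sigma\ge1/\log\lambda$, and
\begin{equation}\label{Cone}
\tfrac N2\phi(Rz)\ge\lambda|x|+|z|-C_0\ \text{ on }\C^d,\qquad\tfrac N2\phi(Rz)\le\lambda|x|+C_0\ \text{ on }\B_3.
\end{equation}
Then the gain $\sigma$ fails on $\Omega$.
\end{prop}
\begin{proof}
Let $p_n<p\le\infty$, so that $\frac{d-1}4-\frac dp>0$. Put $\vartheta:=1-|w|^2-\phi(z)$, which is comparable to $\delta$, and consider
\[
f:=\dbar\big(R\,w^Nv(z/R)\big).
\]
In $\Omega$ we have $|w|^{N-k}\lesssim_ke^{-N(\phi+\vartheta)/2}$. By \eqref{dbarv}, \eqref{Cone} and $\lambda/R\le N$,
\[
|D^\alpha f|\lessapprox N^{|\alpha|}e^{-|z|/R-N\vartheta/2}.
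\]
We integrate first in $w$, using $\vartheta$ as the radial variable. Then (F2) gives $\|f\|_{\Fs^s_{p,1}}\lessapprox N^{s-1/p}R^{2d/p}$. Also $\sup|f|\lessapprox1$.

Suppose that every closed form in $\Fs^s_{p,1}$ has a solution in $\Fs^{s+\sigma}_{p,\infty}$. Alternatively, suppose that $s=0$, $p=\infty$, and every closed form in $C(\overline\Omega)$ has a solution in $\Co^\sigma$. It is enough to derive a contradiction in both cases. By the open mapping theorem there is a solution of $\dbar u=f$ with
\[
\|u\|_{\Fs^{s+\sigma}_{p,\infty}}\lessapprox N^{s-1/p}R^{2d/p}.
\]
We have $u=Rw^Nv(z/R)-\sum_{j\ge0}U_j(z)w^j$, where the $U_j$ are holomorphic on $\{\phi<1\}$. Put $F(z):=U_N(Rz)/R$.

Let $Z$ be the part of $\Omega$ where $|z|<3R$ and $1/N\le\vartheta\le2/N$. Choose a dyadic $\eps\approx1/N$ with $\eps<\delta$ on $Z$, and an integer $L>\max(0,s+\sigma)$. By (F3),
\[
\|\eta_\eps*\partial_w^Lu\|_{L^p(Z)}\lessapprox N^{L-\sigma-1/p}R^{2d/p}.
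\]
As $Z$ is invariant under rotations of $w$, the same bound holds for the Fourier component of order $N-L$ in $\arg w$. By the mean value property, this component is
\[
R\,\frac{N!}{(N-L)!}\,w^{N-L}\,(\tilde v-F)(z/R),
\]
where $\tilde v$ is an average of translates of $v$ by vectors of length at most $\eps/R$. In particular
\[
|\tilde v-v|\lesssim\frac{\lambda J}{NR}e^{\lambda|x|}\lesssim e^{\lambda|x|}.
\]
On $Z$ we have $N(\phi+\vartheta)^2\lesssim\lambda^2/N\le1$. Hence $|w|^{N-L}\gtrsim e^{-N\phi/2}\gtrsim e^{-\lambda|x|/R}$ there, by \eqref{Cone}. The $w$-sections of $Z$ have area $\pi/N$. Altogether we obtain
\[
\|e^{-\lambda|x|}(v-F)\|_{L^p(\B_3)}\lessapprox(RN^\sigma)^{-1}+1\lessapprox1.
\]
For large $\lambda$ this contradicts Lemma \ref{Obstruct}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Counter}]
Fix smooth convex functions $g_1,g_2$ on $\R$ that vanish on $(-\infty,1]$, with $g_1(t)=t-2$ for $t\ge3$, $g_2''>0$ on $(1,\infty)$, and $g_2(t)\ge t-C$. Note that $t-2\le g_1(t)\le t$ for $t\ge0$. Put $N_0=1$.

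(i) Let $R_1=1$, $\lambda_k=e^{1/R_k}$ and $R_{k+1}=R_k/(3\lambda_k)$. Define
\[
\phi:=\sum_{k\ge1}\phi_k,\qquad\phi_k(z):=\frac2{N_k}\Big(g_1\Big(\frac{\lambda_k|x|}{R_k}\Big)+g_2\Big(\frac{|z|}{R_k}\Big)\Big).
\]
The integers $N_k>N_{k-1}$ are chosen so large that $N_kR_k\ge\lambda_k^{d+1}$ and $\|\phi_k\|_{C^k(\B_{k+3})}\le2^{-k}/N_{k-1}$. Then $\phi$ is smooth, convex and proper, and its Hessian is positive definite for $z\ne0$. So $\Omega=\{|w|^2+\phi<1\}$ is bounded, smooth and convex, and it is strongly convex off the circle $\{z=0,\ |w|=1\}$.

On $\B_{3R_k}$ the terms $\phi_j$ with $j<k$ vanish, and $N_k\sum_{j>k}\phi_j\le1$. Thus $(\lambda_k,R_k,N_k)$ satisfies \eqref{Cone}, and Proposition \ref{Lift} applies with $\sigma=0$.

(ii) Let $N_k=R_k^{-m}$ and $\lambda_k=\log(1/R_k)$, and define
\[
\phi:=|z|^m+\sum_{k\ge1}\phi_k,\qquad\phi_k(z):=\frac2{N_k}g_1\Big(\frac{\lambda_k|x|}{R_k}\Big).
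\]
The $R_k\le2^{-k-1}$ are reciprocals of integers. We choose them inductively, so small that
\[
N_kR_k\ge\lambda_k^{d+1},\qquad R_k^{m-1}\lambda_k\le2^{-k}/N_{k-1},\qquad3R_{k+1}\le R_k/\lambda_k.
\]
Again the terms with $j<k$ vanish on $\B_{3R_k}$, and $N_k\sum_{j>k}\phi_j\lesssim1$ there. Moreover $N_k|R_kz|^m=|z|^m$. So \eqref{Cone} holds, and Proposition \ref{Lift} applies with $\sigma=1/m$.

On bounded sets $\|\phi_k\|_{C^{m-1,\alpha}}\lesssim R_k^{1-\alpha}\lambda_k^m$, which is summable for $\alpha<1$. Finally let $e=(e',e_n)\in P_\zeta$. We use the inequality $|a+e'|^m+|a-e'|^m\ge2|a|^m+2|e'|^m$ and the convexity of the $\phi_k$ to get
\[
2|e'|^m+2|e_n|^2\le2\vartheta(\zeta)-\vartheta(\zeta+e)-\vartheta(\zeta-e)\le2\vartheta(\zeta).
\]
Hence $\tau_n\lesssim\delta^{1/m}$.
\end{proof}

\section{Additional Results for $(0,n-1)$-Forms}\label{SecTop}

Let $b\Omega\in C^3$. The second and third derivatives of the function $\varrho$ from Section \ref{SecKernel} are then bounded on $\C^n$. Fix $z\in\Omega$; all constants below are independent of $z$. Let $H\ge0$ be the real Hessian of $\varrho$ at $\zeta$, and note that $|He|^2\lesssim H[e,e]$ for every vector $e$. We consider the following functions of $\zeta$:
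\[
v:=\zeta-z,\quad\Phi:=2\partial\varrho_\zeta(v)=d\varrho_\zeta(v)-i\,d\varrho_\zeta(iv),\quad\Psi:=\re\Phi-\varrho(\zeta),\quad\hf:=|Hv|+|H(iv)|.
\]
Convexity gives $\Psi\ge-\varrho(z)>0$. Differentiating, we find
\begin{equation}\label{dPhi}
d\Phi=2\partial\varrho+H[v,\cdot]-iH[iv,\cdot],\qquad d\Psi=H[v,\cdot].
\end{equation}
For a small constant $c_0>0$ put
\[
\Gc:=\{\zeta\in\overline\Omega:|\varrho|+\hf\le c_0\},\qquad\Tc:=\{\zeta\in\overline\Omega:\tfrac14\Psi\le|\Phi|\le\tfrac12\Psi\}.
\]

\begin{lem}\label{Slice}
If $c_0$ is small enough, then for $0\le\beta<2n-2$ and every measurable $g\ge0$ on $\C$,
\[
\int_\Gc\frac{g(\Phi)}{|v|^\beta}\,d\zeta\lesssim\int_\C g,\qquad\int_{\Gc\cap\Tc}\frac{d\zeta}{|\Phi|^2|v|^\beta}\lesssim1.
\]
\end{lem}
\begin{proof}
Cover $\Gc$ by a bounded number of balls of radius $c_0$ with centers $\zeta_0\in\Gc$. On such a ball $\hf\lesssim c_0$. We slice the ball by the complex lines parallel to $\nabla\varrho(\zeta_0)$. By \eqref{dPhi}, on each slice $\Phi$ is a linear function of slope $|\nabla\varrho(\zeta_0)|\gtrsim1$ plus an $O(c_0)$-Lipschitz function, while $\Psi$ is $O(c_0)$-Lipschitz. So for small $c_0$, the function $\Phi$ is bi-Lipschitz on each slice, and
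\[
|\Psi(\zeta_1)-\Psi(\zeta_2)|\le|\Phi(\zeta_1)-\Phi(\zeta_2)|
\]
for any two points of the slice. If both points lie in $\Tc$, this gives $\Psi(\zeta_1)\le3\Psi(\zeta_2)$, and hence $|\Phi(\zeta_1)|\le6|\Phi(\zeta_2)|$.

Thus on each slice the integral of $g(\Phi)$ is $\lesssim\int g$, and the integral of $\mathbf 1_\Tc|\Phi|^{-2}$ is bounded. Finally $|v|\ge|v'|$, where $v'\in\C^{n-1}$ is the component of $v$ orthogonal to the slices, and $|v'|^{-\beta}$ is locally integrable.
\end{proof}

The next lemma completes case (e) of Theorem \ref{Weighted}.

\begin{lem}\label{TopLayer}
If $q=n-1$, then $\int_{\Omega^\eps}A^{-13}\Mc\,d\zeta\lesssim1$.
\end{lem}
\begin{proof}
Here $\Mc=|v|^{1-2n}+\delta(\zeta)^{-2}|v|^{3-2n}$, and the first term is integrable. Let $\zeta\in\Omega^\eps$ and $e\in P_\zeta$. For $0<t\le1$,
\[
t^2H[e,e]\le\varrho(\zeta+te)+\varrho(\zeta-te)-2\varrho(\zeta)+Ct^3\lesssim\eps+t^3.
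\]
Taking $t=\eps^{1/3}$ we get $|He|\lesssim\eps^{1/6}$. So on $X:=\Omega^\eps\cap\{A\le\Lambda\}$ we have $\hf\lesssim\Lambda\eps^{1/6}$. We also have $|\Phi|\lesssim\Lambda\eps$ on $X$, by Lemma \ref{Geom} (iv).

If $\Lambda\eps^{1/6}$ is small, then $X\subset\Gc$, and Lemma \ref{Slice} gives $\int_X|v|^{3-2n}\lesssim\Lambda^2\eps^2$. Otherwise $\int_X|v|^{3-2n}\lesssim1\lesssim\Lambda^{12}\eps^2$. Now sum over dyadic $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sup}]
By dilating and mollifying $f$, and taking a weak-$*$ limit of solutions, we may assume that $f$ is smooth on $\overline\Omega$. Henkin's solution for convex domains \cite[Section 11.2]{CS} is the sum of the Bochner--Martinelli integral of $f$ over $\Omega$ and a constant multiple of
\[
\int_{b\Omega}\frac{b\wedge\partial\varrho\wedge(\dbar_zb)^{n-2}}{\Phi\,|v|^{2n-2}}\wedge f.
\]
The Bochner--Martinelli integral is $O(\|f\|_\infty)$. Each coefficient of the boundary integral has the form $\int_{b\Omega}\Phi^{-1}E\,f\wedge d\zeta_1\wedge\dots\wedge d\zeta_n$, where $|E|\lesssim|v|^{3-2n}$ and $|\nabla_\zeta E|\lesssim|v|^{2-2n}$ on $\overline\Omega$.

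Let $\chi$ be smooth, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,\infty)$. Put $k:=\chi(|\Phi|/\Psi)\Phi^{-1}E$. This function vanishes near $\zeta=z$, so $k\in C^1(\overline\Omega)$. On $b\Omega$ we have $|\Phi|\ge\Psi$, so $k=\Phi^{-1}E$ there. Since $\dbar f=0$, Stokes' theorem reduces the proof to the bound $\int_\Omega|\dbar k|\lesssim1$.

The function $k$ is supported in $S:=\{|\Phi|\ge\Psi/4\}$. On $S$ we have $|\varrho|\le5|\Phi|\lesssim|v|$. By \eqref{dPhi}, $|\dbar\Phi|\lesssim\hf$, and therefore
\begin{equation}\label{dk}
|\dbar k|\lesssim\frac1{|\Phi|^{3/2}|v|^{2n-5/2}}+\frac{\hf+\mathbf 1_\Tc}{|\Phi|^2|v|^{2n-3}}\qquad\text{on }S.
\end{equation}
Let $\kappa:=\frac1{4n+16}$, and let $\eps_0$ be a small constant. Where $|\Phi|\ge\eps_0$, the right side of \eqref{dk} is bounded. The part of $S$ where $|\Phi|<\eps_0$ and $\hf\le|\Phi|^\kappa$ lies in $\Gc$. Its contribution is bounded by Lemma \ref{Slice}, because $|\Phi|^{-3/2}$ and $|\Phi|^{\kappa-2}$ are locally integrable in the plane.

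It remains to treat the sets
\[
Y_\eps:=\{\zeta\in S:\eps/2<|\Phi|\le\eps,\ \hf>|\Phi|^\kappa\},\qquad\eps=2^{-j}\eps_0.
\]
On $Y_\eps$ we have $|v|\gtrsim\hf\gtrsim\eps^\kappa$, so $|\dbar k|\lesssim\eps^{-2-(2n-2)\kappa}$. We shall prove that
\begin{equation}\label{Thin}
|Y_\eps|\lesssim\eps^{5/2-8\kappa}.
\end{equation}
Since $(2n+6)\kappa<\frac12$, the sum over $\eps$ then converges and the theorem follows.

For $\zeta\in Y_\eps$ consider
\[
\Delta:=\varrho(z)-\varrho(\zeta)-d\varrho_\zeta(z-\zeta)=\int_0^1t\,H_{z+tv}[v,v]\,dt.
\]
We have $\Delta=\Psi+\varrho(z)\le4\eps$. The function $t\mapsto H_{z+tv}[v,v]$ is nonnegative and Lipschitz, so $H[v,v]^2\lesssim\Delta$. Hence $|Hv|\lesssim\eps^{1/4}$. As $\hf\gtrsim\eps^\kappa$ and $\eps_0$ is small, it follows that $H[iv,iv]\gtrsim\eps^{2\kappa}$. Moreover $\varrho$ is convex with globally Lipschitz gradient, so
\begin{equation}\label{Grad}
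|\nabla\varrho(\zeta)-\nabla\varrho(z)|^2\lesssim\Delta\lesssim\eps\qquad\text{on }Y_\eps.
\end{equation}

Fix $\zeta_0\in Y_\eps$. Let $v_0=\zeta_0-z$, and let $\nu$ be the unit vector along $\nabla\varrho(\zeta_0)$. Define a map with bounded $C^2$ norm by
\[
F(\zeta):=\big(\varrho(\zeta),\ \im\Phi(\zeta),\ d\varrho_\zeta(iv_0)\big)\in\R^3.
\]
By \eqref{Grad}, $F(Y_\eps)$ lies in a box of volume $O(\eps\cdot\eps\cdot\eps^{1/2})$. By \eqref{dPhi}, after one row operation the rows of $dF(\zeta_0)$ are $d\varrho$, $\im(2\partial\varrho)$ and $H[iv_0,\cdot]$. We evaluate them on the vectors $\nu$, $i\nu$, $iv_0$. Since $2\partial\varrho(iv_0)=i\Phi(\zeta_0)=O(\eps)$, the determinant equals
\[
|\nabla\varrho(\zeta_0)|^2H[iv_0,iv_0]+O(\eps)\gtrsim\eps^{2\kappa}.
\]
So on the real span $\Sigma$ of these three bounded vectors, both the Jacobian and the least singular value of $dF(\zeta_0)$ are $\gtrsim\eps^{2\kappa}$.

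Let $B$ be the ball of radius $c\eps^{2\kappa}$ about $\zeta_0$, with $c$ small. On every slice of $B$ parallel to $\Sigma$, the map $F$ is injective and has Jacobian $\gtrsim\eps^{2\kappa}$. By Fubini's theorem,
\[
|Y_\eps\cap B|\lesssim\eps^{5/2-2\kappa}\eps^{2\kappa(2n-3)}.
\]
The set $Y_\eps$ is covered by $O(\eps^{-4n\kappa})$ such balls. This gives \eqref{Thin}.
\end{proof}

\end{document}
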